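# Global dimension breaking for water waves with weak surface tension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Groves, Sun and Wahlén proved that a local branch of transversely periodic solitary water waves bifurcates from each Iooss–Kirchgässner line solitary wave. We prove that, at fixed wave speed, the branch continues to a path along which the minimal transverse period tends to infinity. Along subsequences, the waves converge to fully localised solitary waves. The result holds for every Bond number in $(0,1/3)$, and also in infinite depth. The main tool is a cone, defined by a partial Fourier transform, which replaces the maximum principle for the Davey–Stewartson equation.

## 1. Introduction

### The problem

A gravity–capillary wave travelling with unit speed in the $x$-direction, on water of depth $h\in(0,\infty]$, solves

$$
\begin{aligned}
\Delta\phi&=0, && -h<y<\eta(x,z),\\
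\phi_y&=0, && y=-h\quad(\text{if }h<\infty),\\
\phi_y-\eta_x\phi_x-\eta_z\phi_z&=-\eta_x, && y=\eta,\\
-\phi_x+\tfrac12|\nabla\phi|^2+\alpha\eta-\beta\operatorname{div}\frac{\nabla\eta}{\sqrt{1+|\nabla\eta|^2}}&=0, && y=\eta .
\end{aligned}\tag{1}
$$

Let $f(s)=s\coth hs$, with $f(s)=s$ if $h=\infty$, and set

$$\beta=\tfrac12f'(1),\qquad \alpha_0=f(1)-\beta,\qquad \alpha=\alpha_0+\varepsilon^2 .$$

For finite $h$ this is exactly the regime of [GSW1], with the carrier wavenumber rather than the depth scaled to one. Their $\mu_0,\alpha_0,\beta_0,\varepsilon^2$ are our $h,h\alpha_0,\beta/h,h\varepsilon^2$. As $h$ ranges over $(0,\infty)$, the Bond number $\beta/(\alpha_0h^2)$ ranges over $(0,1/3)$.

Put $\Omega_\ell=\mathbb R\times(\mathbb R/\ell\mathbb Z)$ and $\Omega_\infty=\mathbb R^2$. The Fourier variable is $k=(\xi,\kappa)$, and the dual group carries the Plancherel measure. Define

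$$\langle k\rangle=1+|k|,\qquad |\eta|_j=\|\langle k\rangle^4\hat\eta\|_{L^j}\quad(j=1,2).$$

A *wave of period* $\ell\in(0,\infty]$ is a classical solution of (1) over $\Omega_\ell$ with $|\eta|_1+|\eta|_2<\infty$ and $\nabla\phi\in L^2$. In particular $\eta\in C^4\cap H^4$, and $\eta$ vanishes at infinity in $\Omega_\ell$. A nonzero wave with $\ell=\infty$ is *fully localised*. Functions with different finite periods are compared by dilating $z$.

### Previous results

* Line ($z$-independent) solitary waves of elevation and depression are due to Iooss and Kirchgässner [IK], and to Iooss and Kirrmann [IKi] for $h=\infty$.
* The main theorem of Groves, Sun and Wahlén [GSW1] gives, for $h<\infty$, a local branch of waves of finite period bifurcating from these line waves. Its parameter lies in an unquantified, $\varepsilon$-dependent neighbourhood of zero. The analogous results for strong surface tension [GHS] and for the Davey–Stewartson equation [GSW2] are also local.
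* Buffoni, Groves and Wahlén constructed a fully localised wave for $h<\infty$ by a variational method [BGW1], and two symmetric ones for $h=\infty$ [BGW2].
* Milewski and Wang [MW] found numerically, in a cubic truncation of the deep-water equations, that transversely periodic waves bridge line waves and fully localised waves.

To my knowledge, this bridge has not been proved for (1), and the local branch has not been continued. We do both. The positive constants $a_1,a_2,q_*,L_*$ below depend only on $h$ and are defined in Sections 2 and 3.

**Theorem 1.** *Fix $h\in(0,\infty]$ and a sign $\pm$. There are $\varepsilon_0,C>0$ such that, for each $\varepsilon\in(0,\varepsilon_0)$, there is a continuous path*
$$[0,\infty)\ni s\mapsto(\ell(s),\eta(s))$$
*of waves of finite period $\ell(s)$, even in $x$ and in $z$, with the following properties.*

**(a)** *The wave $\eta(0)$ is a line solitary wave. As $\varepsilon\to0$,*
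$$\eta(0)=\pm2\varepsilon q_*^{-1/2}\operatorname{sech}(\varepsilon x/\sqrt{a_1})\cos x+o(\varepsilon),\qquad \varepsilon\ell(0)\to\sqrt{a_2}\,L_* .$$
*The path is analytic near $s=0$, with $\ell(s)=\ell(0)+O(s^2)$. The only even waves near $(\ell(0),\eta(0))$ are $\eta(0)$, the waves $\eta(s)$ with $s$ small, and their half-period translates.*

**(b)** *For every $s>0$, the wave $\eta(s)$ depends on $z$ and has minimal period $\ell(s)$.*

**(c)** *$\ell(s)\to\infty$ as $s\to\infty$. In particular, every $\ell>\ell(0)$ occurs as a minimal period.*

**(d)** *Every sequence $s_n\to\infty$ has a subsequence along which*
$$\|\eta(s_n)-\eta_\infty\|_{C^3(\{|z|\le\ell(s_n)/2\})}\to0,$$
*where $\eta_\infty$ is a fully localised wave with the same parameters, even in $x$ and $z$.*

**(e)** *Along the whole path, $|\eta|_1\le C\varepsilon$, $|\eta|_2\le C$ and $\pm\eta|_{x=z=0}\ge\varepsilon/C$.*

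For finite $h$, part (a) is the local bifurcation of [GSW1]. The global statements (b)–(e) are the new result. For $h=\infty$ the local bifurcation also appears to be new. For finite $h$, so does the consequence that there are two distinct symmetric fully localised waves. I do not claim that $\ell(s)$ is monotone or that $\eta_\infty$ is unique.

### Method

We reduce (1), uniformly in the period, to a perturbation of the Davey–Stewartson equation

$$-\Delta u+u=u\,P(|u|^2),\qquad P=p(D),\quad p(\xi,\kappa)=\theta+(1-\theta)\frac{\xi^2}{\xi^2+\gamma\kappa^2},\tag{2}$$

where $0<\theta\le1$ and $\gamma>0$. The reduction is a variant of that in [BGW1].

For the local equation $\theta=1$, bifurcation of this kind goes back to Dancer [D]. For $\theta<1$ the kernel of $P$ changes sign, so the usual maximum-principle arguments are unavailable. However, after a Fourier transform in $x$ only, $P$ preserves both positivity and monotonicity in $z$. We show that the solutions in the resulting cone form a compact, isolated set, up to and including infinite period. A parity argument then applies to the perturbed equation. No uniqueness or nondegeneracy is needed away from the bifurcation point.

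The use of Fourier-side positivity is inspired by [A, LS]. We also adapt blow-up [GS], integral estimates for stable solutions [F], the small-domain maximum principle [BN], and de la Vallée Poussin's device of a nonnegative trigonometric polynomial.

**Notation.** We write $(\cdot,\cdot)$ and $\langle\cdot,\cdot\rangle$ for the real inner products of $L^2$ and $H^1$. The $H^1$ norm is $\|\cdot\|$ and the $L^r$ norm is $\|\cdot\|_r$. Sobolev constants on $\Omega_L$ are uniform when $L$ is bounded away from zero.

## 2. A reduction uniform in the period

Write (2) as $F_0(L,\zeta)=0$, where

$$F_0(L,\zeta)=\zeta-(1-\Delta)^{-1}\big(\zeta P|\zeta|^2\big),\qquad \zeta\in H^1(\Omega_L;\mathbb C).$$

The linear maps $S,E$ and the nonlinear map $\Theta$ in the next statement are constructed in its proof.

**Proposition 2.** *There are $\theta\in(0,1]$ and $\gamma,r_1>0$, depending only on $h$, with the following property. Given $R,L_1>0$, for small $\varepsilon$ and all $L\in[L_1,\infty]$ there is a map $F_\varepsilon(L,\cdot)$ from the ball $\{\|\zeta\|<R\}$ into $H^1(\Omega_L;\mathbb C)$ such that:*

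1. *Each zero $\zeta$ gives a wave $\eta=S\zeta+\Theta(S\zeta)$ of period $\ell=\sqrt{a_2}L/\varepsilon$, with $E\eta=\zeta$. Every wave of this period with $|\eta|_1<r_1$ and $\|E\eta\|<R$ arises in this way.*
2. *$F_\varepsilon(L,0)=0$, and $\|F_\varepsilon-F_0\|+\|D_\zeta F_\varepsilon-D_\zeta F_0\|\le C\varepsilon^{1/4}$ uniformly in $L$.*
3. *For finite $L$, the map $F_\varepsilon$ is real analytic in $(L,\zeta)$. It converges to $F_0$ with all derivatives, locally uniformly, as $\varepsilon\to0$.*
4. *$F_\varepsilon$ commutes with translations and reflection in $z$, and with $\zeta\mapsto\overline{\zeta(-x,z)}$. These act on $\eta$ as the same operations in $z$ and as reflection in $x$. On $z$-independent functions, $F_\varepsilon$ does not depend on $L$.*

**Proof.** *Step 1: the functional.* Let $T(\eta)=\frac12\int|\nabla\phi|^2$, where $\phi$ solves the first three equations of (1). By Hadamard's formula, the left side of the fourth equation is the $L^2$ gradient of

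$$J(\eta)=\int\Big(\tfrac12\alpha\eta^2+\beta\big(\sqrt{1+|\nabla\eta|^2}-1\big)\Big)-T(\eta).$$

This is the variational principle used in [BGW1].

Choose $\vartheta\in C_c^\infty((-h,0])$ with $\vartheta(0)=1$, and flatten the fluid by $y=y'+\vartheta(y')\eta$. If $U=(U_X,U_y)$ is the gradient of the potential in the new variables $(x,z,y')$, the Dirichlet integrand becomes

$$(I+Q)U\cdot U=(1+\vartheta'\eta)|U_X|^2-2\vartheta U_y\nabla\eta\cdot U_X+\frac{1+\vartheta^2|\nabla\eta|^2}{1+\vartheta'\eta}U_y^2 .$$

Let $\Pi$ be the orthogonal projection of $L^2$ onto gradients, and let $Y=(\vartheta'\eta,0,-\vartheta\eta_x)$. The field $Y$ is divergence free and has the prescribed normal flux. The Neumann problem is therefore $U+\Pi QU=\Pi Y$, and for small $|\eta|_1$,

$$T(\eta)=\tfrac12\sum_{j\ge0}\big(Y,(-\Pi Q)^j\Pi Y\big).$$

The operator $\Pi$ is a horizontal Fourier multiplier. Its symbol $\Pi(k)$ is the orthogonal projection of $L^2(-h,0)^3$ onto $\{(ik\psi,\psi'):\psi\in H^1\}$, so it has norm one. Expanding $Q$ in powers of $(\eta,\nabla\eta)$ gives

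$$J=\tfrac12(g_\varepsilon(D)\eta,\eta)+W(\eta),\qquad W=\sum_{n\ge3}W_n .$$

Each $W_n$ is given by an $n$-linear symbol on $k_1+\dots+k_n=0$. This symbol is independent of $\ell$ and bounded by $C^n\prod\langle k_i\rangle$.

Let $N=W'$. If $|G(k)|\le C\langle k\rangle^{-2}$ and $|\eta|_1,|\eta'|_1$ are small, Young's inequality gives

$$|G(D)(N(\eta)-N(\eta'))|_j\le C(|\eta|_1+|\eta'|_1)\,|\eta-\eta'|_j,\qquad j=1,2,\tag{3}$$

uniformly in $\ell$.

The first terms follow from the standard expansion of the Dirichlet–Neumann operator [CS]; they are recorded in [BGW1, §2.1]. With $M(k)=f(|k|)kk^{\mathsf T}/|k|^2$ and $\mathbf v=M(D)(\eta,0)^{\mathsf T}$, they are

$$
\begin{aligned}
g_\varepsilon&=\varepsilon^2+g,\qquad g(k)=\alpha_0+\beta|k|^2-M_{11}(k),\\
W_3&=\tfrac12\int\eta(|\mathbf v|^2-\eta_x^2),\\
W_4&=-\tfrac\beta8\int|\nabla\eta|^4-\tfrac12\int\eta\mathbf v\cdot M(D)(\eta\mathbf v)-\tfrac12\int\eta^2\mathbf v\cdot\nabla\eta_x .
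\end{aligned}
$$

*Step 2: the linear symbol.* As a function of $s^2$, $f(s)$ has negative second derivative. This is clear for $h=\infty$, and otherwise follows from

$$f(s)=\frac1h+\frac2h\sum_{j\ge1}\frac{s^2}{s^2+(j\pi/h)^2}.$$

Its tangent line at $s^2=1$ is $\alpha_0+\beta s^2$. In particular $\alpha_0>1/h$. Since

$$g(k)=\big[\alpha_0+\beta|k|^2-f(|k|)\big]+\kappa^2f(|k|)/|k|^2,$$

$g$ is comparable to $\langle k\rangle^2$ away from $\pm\mathbf e$, where $\mathbf e=(1,0)$. Near $\mathbf e$,

$$g=a_1(\xi-1)^2+a_2\kappa^2+O(|k-\mathbf e|^3),\qquad a_1=\beta-\tfrac12f''(1)>0,\quad a_2=f(1).$$

*Step 3: the reduced equation.* Take $\chi_0\in C_c^\infty((-\frac14,\frac14);[0,1])$ equal to one near zero. Define

$$d_\varepsilon=\varepsilon^2+a_1(\xi-1)^2+a_2\kappa^2,\qquad \chi(k)=\frac{\chi_0(\xi-1)}{(1+\kappa^2)^3},$$

$$\sigma=\chi\sqrt{d_\varepsilon/g_\varepsilon},\qquad G(k)=\frac{1-\chi(k)^2-\chi(-k)^2}{g_\varepsilon(k)} .$$

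By Step 2, uniformly in $\varepsilon$,

$$|\sigma|\le C\langle k\rangle^{-6},\qquad|\sigma-1|\le C|k-\mathbf e|,\qquad|G|\le C\langle k\rangle^{-2}.\tag{4}$$

With $c_0>0$ to be chosen, put

$$A=\varepsilon c_0\,\zeta\Big(\frac{\varepsilon x}{\sqrt{a_1}},\frac{\varepsilon z}{\sqrt{a_2}}\Big),\qquad S\zeta=2\operatorname{Re}\sigma(D)(Ae^{ix}),\qquad \nu=2\varepsilon^2c_0^2\sqrt{a_1a_2}.$$

Then $2(d_\varepsilon(D)(Ae^{ix}),Ae^{ix})=\nu\|\zeta\|^2$. Hence the adjoint $\zeta=S^*\eta$ of $S:H^1\to L^2$ is given by $Ae^{ix}=\nu(\sigma/d_\varepsilon)(D)\eta$, and

$$g_\varepsilon(D)^{-1}=\nu^{-1}SS^*+G(D).\tag{5}$$

By (4), Cauchy–Schwarz, and $\int\langle K\rangle^{-2}\langle\varepsilon K\rangle^{-4}dK\le C|\log\varepsilon|$,

$$|S\zeta|_2\le C\|\zeta\|,\qquad|S\zeta|_1\le C\min\{\varepsilon^{9/10}\|\zeta\|,\ \varepsilon\|\hat\zeta\|_1\}.\tag{6}$$

By (3), if $r_1$ is small and $|\omega|_1<r_1$, the equation $\Theta=-G(D)N(\omega+\Theta)$ has a unique solution with $|\Theta|_1\le r_1$. It is holomorphic in complex-valued $\omega$, and

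$$|\Theta(\omega)|_j\le C|\omega|_1|\omega|_j .\tag{7}$$

Define

$$F_\varepsilon(L,\zeta)=\zeta+\nu^{-1}S^*N\big(S\zeta+\Theta(S\zeta)\big),\qquad E=\nu^{-1}S^*g_\varepsilon(D).$$

By (5), a zero of $F_\varepsilon$ gives a solution of $g_\varepsilon(D)\eta+N(\eta)=0$ with $E\eta=\zeta$. Conversely, let $\eta$ be a solution with $|\eta|_1<r_1$. Both $SE\eta$ and $\eta-SE\eta=-G(D)N(\eta)$ are obtained from $\eta$ by multipliers with values in $[0,1]$. Hence $\eta-SE\eta=\Theta(SE\eta)$ and $F_\varepsilon(L,E\eta)=0$. This proves part 1. Part 4 follows from the construction.

*Step 4: the limit.* The functional

$$\Psi(\omega)=W(\eta)+\tfrac12\big(G(D)N(\eta),N(\eta)\big),\qquad\eta=\omega+\Theta(\omega),$$

has gradient $N(\eta)$. Thus $F_\varepsilon$ is the $H^1$ gradient of $\frac12\|\zeta\|^2+\nu^{-1}\Psi(S\zeta)$. The first homogeneous terms of $\Psi$ are

$$\Psi_3=W_3,\qquad\Psi_4=W_4-\tfrac12(G(D)W_3',W_3').$$

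The holomorphic extension of $\Psi$ is bounded by $C|\omega|_1|\omega|_2^2$. Cauchy's estimate therefore bounds the sum of the remaining terms by $C|\omega|_1^3|\omega|_2^2$. By (6), they contribute $O(\varepsilon^{7/10})$ to $\nu^{-1}\Psi(S\zeta)$ on any fixed complexified ball. The same bound follows for their derivatives.

The support of $\sigma$ gives $\Psi_3(S\zeta)=0$. For the same reason, $\Psi_4(S\zeta)$ contains only terms with two factors $A$ and two factors $\bar A$. Its symbol, including the factors $\sigma$, is bounded.

Suppose the four frequencies lie within a small distance $\delta$ of $\pm\mathbf e$. Put

$$t=f(1)\ge1,\qquad g_2=g(2\mathbf e)=3\beta-1/t>0,\qquad m(k)=\frac{\xi^2}{h|k|^2},$$

with $m=0$ if $h=\infty$. Up to an error $O(\delta+\varepsilon^2)$ in the symbol, we may make the following replacements:

* $\sigma$ by $1$ and $\mathbf v$ by $(t\eta,0)$, letting derivatives act only on $e^{\pm ix}$;
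* $(M_{11},G)$ by $(t+1/t,\,1/g_2)$ on second harmonics;
* $(M_{11},G)$ by $(m,\,1/(\alpha_0-m))$ on the zeroth harmonic.

Then $W_3'$ becomes

$$\tfrac12(3t^2-1)\big(A^2e^{2ix}+\bar A^2e^{-2ix}\big)+\big(t^2-1+2t\,m(D)\big)|A|^2,$$

and $\Psi_4$ becomes $-(q(D)|A|^2,|A|^2)$, where

$$
\begin{aligned}
q&=\tfrac34\beta+t^3-2t+2t^2m+\frac{(3t^2-1)^2}{4g_2}+\frac{(t^2-1+2tm)^2}{2(\alpha_0-m)}\\
&=q_0+\frac{(2t\alpha_0+t^2-1)^2}{2\alpha_0}\,\frac m{\alpha_0-m}.
\end{aligned}
$$

Here $q_0$ is the value at $m=0$. Since $\beta\le\frac12$, we have $g_2\le t-\frac12\le\frac14(3t^2-1)$. Hence

$$q_0\ge t^3+3t^2-2t-1>0.$$

Let $q_*\ge q_0$ be the value of $q$ at $m=1/h$, and choose

$$c_0=(2q_*)^{-1/2},\qquad\theta=\frac{q_0}{q_*},\qquad\gamma=\frac{\alpha_0a_1}{(\alpha_0-1/h)a_2}.$$

Then $\nu^{-1}(q(D)|A|^2,|A|^2)=\frac14(P|\zeta|^2,|\zeta|^2)$.

The true and limiting symbols are both bounded. Their difference is therefore everywhere at most $C(\varepsilon^2+\sum|k_i\mp\mathbf e|^{1/4})$. Young's inequality yields

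$$\big|\nu^{-1}\Psi_4(S\zeta)+\tfrac14(P|\zeta|^2,|\zeta|^2)\big|\le C\varepsilon^{1/4}\|\langle K\rangle^{1/4}\hat\zeta\|_{4/3}^4\le C\varepsilon^{1/4}\|\zeta\|^4 .$$

Polarisation gives the corresponding derivative bounds. This proves part 2.

*Step 5: dependence on $L$.* Changing the period replaces $\kappa$ by $\lambda\kappa$ in all symbols. These extend holomorphically to complex $\lambda$ near $1$, with the same size bounds. Indeed, with $\Lambda=\operatorname{diag}(1,\lambda,1)$ and $\Pi=\Pi(\xi,\kappa)$,

$$\Pi(\xi,\lambda\kappa)=\Lambda\Pi(\Pi\Lambda^2\Pi)^{-1}\Pi\Lambda,$$

where the inverse is taken on the range of $\Pi$. Moreover,

$$|g(\xi,\lambda\kappa)-g(k)|\le C|\lambda-1|\Big(\kappa^2+\frac{\xi^2\kappa^2\langle k\rangle}{|k|^4}\Big)\le C|\lambda-1|\,g(k).$$

Thus $\nu^{-1}\Psi(S\zeta)$ is holomorphic and bounded, uniformly in $\varepsilon$, on a fixed complex neighbourhood in $(\lambda,\zeta)$. Its derivatives of every order are uniformly bounded there after a slight shrinking. Interpolating these bounds with the convergence in Step 4 proves part 3. ∎

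## 3. A compact, isolated set of Davey–Stewartson solutions

In this section $\theta\in(0,1]$ and $\gamma>0$ are arbitrary. An $H^1$ solution of (2) has $uP|u|^2\in L^{4/3}\subset H^{-3/4}$. It therefore lies in the algebra $H^{5/4}$, and by iteration in every $H^j$. The linearisation of (2) at $u$ is $\langle v,\cdot\rangle=B_u(v,\cdot)$, where

$$B_u(v,w)=(P|u|^2,\operatorname{Re}\bar vw)+2(P\operatorname{Re}\bar uv,\operatorname{Re}\bar uw).$$

### 3.1 Varying the period

For $\zeta\in H^1(\Omega_L)$, put

$$\iota\zeta=\mathbf 1_{\{|z|<L/2\}}(\zeta,\nabla\zeta)\in L^2(\mathbb R^2)^3 .$$

When $L_n\to L\in(0,\infty]$, write $\zeta_n\to\zeta$ or $\zeta_n\rightharpoonup\zeta$ for strong or weak convergence of $\iota\zeta_n$ to $\iota\zeta$. Convergence in $L^r$ is likewise understood after extension by zero from the fundamental strip.

Bounded sequences have weakly convergent subsequences. Every $\zeta\in H^1(\Omega_L)$ is a strong limit of functions on $\Omega_{L_n}$: dilate if $L<\infty$, and cut off if $L=\infty$.

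**Lemma 3.** *If $u_n\to u$, $v_n\rightharpoonup v$ and $w_n\rightharpoonup w$, then in $L^2$,*
$$P|u_n|^2\to P|u|^2,\qquad\bar u_nv_n\to\bar uv,\qquad\bar v_nw_n\rightharpoonup\bar vw .$$
*Moreover, $B_{u_n}(v_n,w_n)\to B_u(v,w)$.*

**Proof.** The statements about products follow from $u_n\to u$ in $L^4$, the Sobolev bounds and Rellich's theorem. It remains to see that $P$ preserves strong $L^2$ convergence. For $L<\infty$ this follows by dilation. For $L=\infty$ and $\psi,\psi'\in C_c^\infty(\mathbb R^2)$, the quantities $(P\psi,\psi')$ and $\|P\psi\|_2^2$ on $\Omega_{L_n}$ are Riemann sums in $\kappa$. They converge to their values on $\mathbb R^2$. Density and $0\le P\le1$ finish the proof. ∎

Let

$$H_L=\{\zeta\in H^1(\Omega_L;\mathbb C):\ \zeta(-x,z)=\overline{\zeta(x,z)},\ \ \zeta(x,-z)=\zeta(x,z)\}.$$

We give $\mathcal E=\{(L,\zeta):0<L\le\infty,\ \zeta\in H_L\}$ the metric

$$|1/L-1/L'|+\|\iota\zeta-\iota\zeta'\|_2 .$$

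For finite $L$, this is the topology obtained by dilating to a fixed period.

### 3.2 The cone

Define the partial transform $\tilde v$ by $v(x,z)=\int\tilde v(\xi,z)e^{i\xi x}d\xi$. The first symmetry in the definition of $H_L$ says that $\tilde\zeta$ is real. Write

* $v\succeq0$ if $\tilde v\ge0$;
* $v\succeq_o0$ if $v$ is odd in $z$ and $\tilde v\ge0$ for $0<z<L/2$.

Both cones are preserved by complex conjugation and by multiplication by functions $u\succeq0$.

For fixed $\xi\ne0$, the operator $P$ acts as

$$\theta+(1-\theta)\xi^2(\xi^2-\gamma\partial_z^2)^{-1}.$$

The resolvent has a positive kernel, both on $\mathbb R/L\mathbb Z$ and on $(0,L/2)$ with Dirichlet conditions. Consequently **$P-\theta$ preserves both cones**. Also, $P$ preserves integrals in $z$ over a period. For $L=\infty$, a period means the whole line.

Define

$$\mathcal D=\{(L,u)\in\mathcal E:\ F_0(L,u)=0,\ \ u\succeq0,\ \ -u_z\succeq_o0,\ \ u_z\not\equiv0\}.$$

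For a general function $v$, let $v^\#$ be the function with partial transform $|\tilde v|$. Then $\|v^\#\|\le\|v\|$.

**Lemma 4.** *Let $(L,u)\in\mathcal D$, $\rho=|u|^2$ and $V=P\rho$, regarded as functions on $\mathbb R^2$.*

**(a)** *Almost everywhere, $\tilde u>0$ and $\tilde V>0$. Also $-\tilde u_z>0$ almost everywhere in $0<z<L/2$.*

**(b)** *We have $|u(x,z)|\le u(0,z)$, $|V(x,z)|\le V(0,z)$ and $\theta\rho(0,z)\le V(0,z)$. Both $u(0,\cdot)$ and $V(0,\cdot)$ are nonincreasing on $(0,L/2)$.*

**(c)** *For $v\in C_c^\infty(\mathbb R^2;\mathbb C)$, with integrals and norm over $\mathbb R^2$,*
$$\max\Big\{\theta\int\rho|v|^2,\ \Big|\int V|v|^2\Big|\Big\}\le\int V|v^\#|^2\le\|v\|^2 .\tag{8}$$

**(d)** *For real $\psi\in C_c^\infty(\mathbb R\times(0,L/2))$, even in $x$,*
$$2\theta\int\rho^2\psi^2\le\int\rho|\nabla\psi|^2 .\tag{9}$$

**Proof.** The cone properties give $\tilde V\ge\theta\tilde\rho\ge0$ and $-V_z\succeq_o0$. This proves (b).

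For (a), use

$$\tilde u=(1+\xi^2-\partial_z^2)^{-1}(\tilde V*\tilde u),$$

where the convolution is in $\xi$. Let $I$ be the set of $\xi$ for which $\tilde u(\xi,\cdot)\not\equiv0$. It has positive measure, and $\tilde u>0$ on $I\times\mathbb R$. There is $\delta>0$ with $|I\cap(I-\xi)|>0$ for $|\xi|<\delta$. Hence $\tilde\rho$ and $\tilde V$ are positive for $|\xi|<\delta$.

The displayed equation now shows that $I$ contains, up to a null set, the $\delta$-neighbourhood of its essential support. So $I$ has full measure, and $\tilde u,\tilde V>0$. The function $w=-u_z$ satisfies

$$(1-\Delta)w=Vw+2uP\operatorname{Re}\bar uw .$$

Positivity of the Dirichlet resolvent gives $\tilde w>0$ in the half strip.

For (c) and (d) we use a Perron–Frobenius observation. Work in the space of $H^1$ functions with real transform, or in its odd subspace, with the corresponding cone. Let $b$ be a compact symmetric bilinear form that is nonnegative on pairs from the cone. Suppose that $w$ lies in the cone, that $\langle w,\cdot\rangle=b(w,\cdot)$, and that $b(w,v)>0$ for every nonzero $v$ in the cone. Then

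$$b(v,v)\le\|v\|^2\quad\text{for all }v.$$

To see this, split $v=v^+-v^-$ according to the sign of its transform, using the half strip in the odd case. Replacing $v$ by $v^++v^-$ preserves the norm and does not decrease $b(v,v)$. So the largest eigenvalue $\mu$ of $b$ has an eigenvector $v$ in the cone. Then $\mu\langle v,w\rangle=b(v,w)=\langle v,w\rangle>0$, and $\mu=1$.

Apply the observation to $b(v,v')=(V,\operatorname{Re}\bar vv')$ and $w=u$. Do so on $\Omega_{jL}$, with $j$ large enough for one period to contain the $z$-support of $v^\#$. This gives the second inequality in (8). The first follows by taking absolute values in the convolution formula, since $\tilde V\ge\theta\tilde\rho\ge0$.

Finally, apply the observation in the odd space to $b=B_u$ and $w=-u_z$. Test with $u\psi$, where $\psi$ is extended oddly. Equation (2) gives

$$\|u\psi\|^2-\int V|u\psi|^2=\int|u|^2|\nabla\psi|^2 .\tag{10}$$

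Since $P\ge\theta$ as an operator, (9) follows. ∎

### 3.3 A priori estimates

**Proposition 5.** *There are $L_0,C>0$ such that every $(L,u)\in\mathcal D$ satisfies $L\ge L_0$, $\|u\|_{C^{1,1/2}}\le C$, $u(0,0)\ge1$, and*
$$|u|+|\nabla u|\le Ce^{-(|x|+|z|)/2}\qquad\text{for }|z|\le L/2 .$$

**Proof.** The lower bound on $u(0,0)$ follows from

$$\|u\|^2=(P\rho,\rho)\le\|u\|_4^4\le u(0,0)^2\|u\|_2^2.$$

The pair $(u,V)$ solves the elliptic system

$$-\Delta u+u=Vu,\qquad(\partial_x^2+\gamma\partial_z^2)(V-\theta\rho)=(1-\theta)\rho_{xx}.\tag{11}$$

By interior estimates, $L^\infty$ bounds on $u$ and $V$ give $C^{1,1/2}$ bounds on both. We will also use Liouville's theorem in the following form: in a bounded entire solution of the second equation with $\rho=0$, the function $V$ is constant.

*Step 1: boundedness.* Suppose that $m_n=V_n(0,0)\to\infty$ along a sequence in $\mathcal D$. By Lemma 4(b), the functions

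$$m_n^{-1/2}u_n(m_n^{-1/2}\,\cdot),\qquad m_n^{-1}V_n(m_n^{-1/2}\,\cdot)$$

are bounded. By interior estimates, a subsequence converges locally uniformly to a pair $(u',V')$. It solves the second equation in (11), and $V'(0,0)=1$. Rescaling (8) gives

$$\theta\int|u'|^2|v|^2\le\int|\nabla v|^2,\qquad\int V'|v|^2\le\int|\nabla v|^2 .$$

In the plane there are test functions that equal one on any given ball and have arbitrarily small Dirichlet integral. Hence $u'=0$, and so $V'\equiv1$. This contradicts the second inequality.

Thus $u$ and $V$ are uniformly bounded in $C^{1,1/2}$. Poincaré's inequality then gives

$$(2\pi/L)^2\|u_z\|_2^2\le\|u_z\|^2=B_u(u_z,u_z)\le C\|u_z\|_2^2,$$

so $L\ge L_0>0$.

*Step 2: decay in $z$.* Let $8\le r\le L/2$. Take a radial cutoff $\psi_1$ supported in the open disc of radius $r/2$ about $(0,r/2)$, equal to one on the concentric disc of radius $r/4$. Put $\psi=\psi_1^2$ in (9) and apply Cauchy–Schwarz. This gives

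$$\int|u|^4\psi_1^4\le C\int|\nabla\psi_1|^4\le Cr^{-2}.$$

The smaller disc contains at least $cr$ disjoint unit discs centred on $x=0$. By the local supremum estimate for the first equation in (11), and by monotonicity, each contributes at least $c\,u(0,r)^4$. Hence $\rho(0,r)\le Cr^{-3/2}$.

It follows that $\int\rho(0,z)\,dz\le C$ over a period. The function $V(0,\cdot)$ has the same integral and is nonincreasing on $(0,L/2)$. Therefore

$$|V(x,z)|\le V(0,z)\le C/|z|\qquad(0<|z|\le L/2).\tag{12}$$

*Step 3: decay in $x$.* We claim that $|V|\le\frac14$ for $|x|\ge R_0$, with $R_0$ uniform over $\mathcal D$. Each $V$ is even in $x$ and tends to zero at infinity. So if the claim fails, there is a sequence for which

$$x_n=\max\{x:\ \max_z|V_n(x,z)|\ge\tfrac14\}\to\infty .$$

Pass to a subsequence such that $(u_n,V_n)(\cdot+jx_n,\cdot)$ converges locally uniformly to a bounded entire solution $(u^{(j)},V^{(j)})$ of (11), for $j=0,1,2$. Assume also that $L_n$ converges in $[L_0,\infty]$.

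If $u^{(j)}=0$, then $V^{(j)}$ is constant, and the constant is zero. This follows from (12) when $L_n\to\infty$. Otherwise it follows from the equality of the $z$-averages of $V_n$ and $\rho_n$.

For $x>x_n$, Kato's inequality gives $-\Delta|u_n|+\frac34|u_n|\le0$. Hence $|u_n|\le Ce^{-(x-x_n)/2}$ there. So $u^{(2)}=0$ and $V^{(2)}=0$. On the other hand, (12) shows that $|V_n(x_n,z)|$ reaches $\frac14$ at bounded values of $z$. Thus $V^{(1)}\ne0$, and consequently $u^{(1)}\ne0$.

Fix $z$. The measures $e^{ij\xi x_n}\tilde V_n(\xi,z)\,d\xi$ have bounded total variation. They converge vaguely to the partial transform $\mu_j$ of $V^{(j)}(\cdot,z)$, and $\mu_2=0$. For every real $a$,

$$0\le\big(1-\sqrt2\cos(\xi x_n+a)\big)^2=2-2\sqrt2\cos(\xi x_n+a)+\cos(2\xi x_n+2a).$$

Multiply by $\tilde V_n\ge0$ and pass to the limit. We obtain $\operatorname{Re}(e^{ia}\mu_1)\le\mu_0/\sqrt2$ for all $a$, that is,

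$$|\mu_1|\le\mu_0/\sqrt2 .$$

For $v\in C_c^\infty(\mathbb R^2)$, the partial transform of $|v^\#|^2$ is continuous in $\xi$ and dominates the modulus of that of $|v|^2$. Hence, for each $z$,

$$\Big|\int V^{(1)}|v|^2dx\Big|\le\frac1{\sqrt2}\liminf_n\int V_n|v^\#|^2dx .$$

The integrals on the right are nonnegative. Fatou's lemma and (8) give

$$\int V^{(1)}|v|^2\le\|v\|^2/\sqrt2 .$$

By density this holds for all $v\in H^1(\mathbb R^2)$. Take $v=u^{(1)}e^{-|(x,z)|/2}\ne0$. Identity (10) gives

$$(1-2^{-1/2})\|v\|^2\le\tfrac14\|v\|_2^2 .$$

This is impossible because $1-2^{-1/2}>\frac14$. The claim follows.

*Step 4: exponential decay.* By Steps 2 and 3, $|V|\le\frac14$ in the fundamental strip outside a fixed box. The periodic function

$$e^{-|x|/2}\big(e^{-|z|/2}+e^{-(L-|z|)/2}\big),\qquad |z|\le L/2,$$

is a weak supersolution of $-\Delta+\frac34$. Comparison gives the stated bound for $u$. Interior estimates give it for $\nabla u$. ∎

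### 3.4 The line soliton

Let $u_*=\sqrt2\operatorname{sech}x$. The next lemma is essentially the spectral result of [GSW1, GSW2], with an added positivity statement. Set

$$\mathcal A_\kappa=-\partial_x^2+1+\kappa^2-u_*^2-2u_*\,p(D_x,\kappa)\,u_* .$$

**Lemma 6.** *There are $\kappa_*>0$ and a real even function $v_*(x)$, with $\tilde v_*>0$, having the following property. For $L<\infty$, the solutions with real transform of the linearisation at $u_*$ are spanned by $v_*\cos\kappa_*z$ and $v_*\sin\kappa_*z$ if $\kappa_*L\in2\pi\mathbb N$. Otherwise they vanish. Moreover,*
$$\partial_\kappa(\mathcal A_\kappa v_*,v_*)\big|_{\kappa=\kappa_*}>0.\tag{13}$$

**Proof.** A function with real transform has even real part and odd imaginary part in $x$. On the transverse mode $\kappa$, the linearisation acts on the real part by $\mathcal A_\kappa$. It acts on the imaginary part by $-\partial_x^2+1+\kappa^2-u_*^2$, which is positive on odd functions.

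The operator $\mathcal A_0=-\partial_x^2+1-6\operatorname{sech}^2x$ has spectrum $\{-3,0\}\cup[1,\infty)$. Both eigenvalues are simple, and the kernel is odd. So the mode $\kappa=0$ contributes nothing.

The family $\mathcal A_\kappa-\kappa^2$ is nondecreasing in $\kappa\ge0$. Thus the second min–max value of $\mathcal A_\kappa$ is at least $\kappa^2$, and $\mathcal A_\kappa\ge\kappa^2$ on odd functions. The first min–max value is continuous and strictly increasing for $\kappa>0$, and is at least $\kappa^2-3$. It is negative for small $\kappa$, since

$$(\mathcal A_\kappa u_*,u_*)\le\kappa^2\|u_*\|_2^2-2\theta\|u_*\|_4^4 .$$

Hence $\mathcal A_\kappa$ has a kernel at exactly one $\kappa_*>0$, and it is spanned by an even function $v_*$.

Since $\tilde u_*>0$, replacing $v_*$ by $v_*^\#$ does not increase the quadratic form. So we may take $\tilde v_*\ge0$, and the eigenvalue equation gives $\tilde v_*>0$. The derivative in (13) is at least $2\kappa_*\|v_*\|_2^2$. ∎

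Put $L_*=2\pi/\kappa_*$ and $\mathsf b=(L_*,u_*)$.

### 3.5 Compactness and isolation

**Proposition 7.**

1. *The set $\mathcal D\cup\{\mathsf b\}$ is compact in $\mathcal E$.*
2. *Every zero of $F_0$ sufficiently near a given point of $\mathcal D$ belongs to $\mathcal D$.*
3. *Every zero $(L,u)$ of $F_0$ sufficiently near $\mathsf b$ satisfies $u\succeq0$, and either $u_z\succeq_o0$ or $-u_z\succeq_o0$.*

**Proof.** First consider any convergent sequence $(L_n,u_n)\to(L,u)$ of $z$-dependent solutions. Put

$$w_n=-\partial_zu_n/\|\partial_zu_n\|.$$

Along a subsequence, $w_n\rightharpoonup w$. By Lemma 3, $w$ solves the linearised equation at $u$, and

$$\|w\|^2=B_u(w,w)=\lim B_{u_n}(w_n,w_n)=1 .$$

So $w_n\to w$ strongly. If $u_z\ne0$, then $w$ is a positive multiple of $-u_z$. If $u=u_*$, then $w$ is a nonzero multiple of $v_*\sin\kappa_*z$, and $\kappa_*L\in2\pi\mathbb N$.

*Part 1.* By Proposition 5, $\mathcal D$ is precompact. Its limit points are nonzero solutions satisfying both cone conditions. A limit point outside $\mathcal D$ is therefore independent of $z$, and has $L<\infty$. It solves the one-dimensional cubic Schrödinger equation, so it is $u_*$ up to translation and phase. The condition $u\succeq0$ forces $u=u_*$. Finally, $w\succeq_o0$ forces $L=L_*$.

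*Parts 2 and 3.* Let solutions $(L_n,u_n)$ converge to $(L,u)\in\mathcal D\cup\{\mathsf b\}$. It suffices to prove the assertions along a subsequence.

Split $u_n=u_n^+-u_n^-$ according to the sign of $\tilde u_n$. Since $\tilde u>0$ almost everywhere, the sets $\{\tilde u_n<0,\ |z|<L_n/2\}$ meet every bounded set in measure tending to zero. It follows that $u_n^-\to0$ and $u_n^+\to u$. It also follows that $u_n^-/\|u_n^-\|\rightharpoonup0$ along any subsequence on which $u_n^-\ne0$.

Test (2) with $u_n^-$. The left side is $-\|u_n^-\|^2$. Expand the right side and discard the terms that are nonnegative by the cone properties. This gives

$$\|u_n^-\|^2\le B_{u_n^+}(u_n^-,u_n^-)+\|u_n^-\|_4^4 .$$

By Lemma 3, the right side is $o(\|u_n^-\|^2)$. Hence $u_n\succeq0$ for large $n$.

If $u_n$ is independent of $z$, which is possible for large $n$ only near $\mathsf b$, we are done. Otherwise consider $w_n\to w$ as above. In the case of $\mathsf b$, change their signs if necessary. Then $\tilde w>0$ almost everywhere in the half strip.

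Split $w_n=w_n^+-w_n^-$ with $w_n^\pm\succeq_o0$. As before, $w_n^-/\|w_n^-\|\rightharpoonup0$ whenever it is defined. Since $u_n\succeq0$, testing the linearised equation with $w_n^-$ gives

$$\|w_n^-\|^2\le B_{u_n}(w_n^-,w_n^-)=o(\|w_n^-\|^2).$$

So $w_n^-=0$ for large $n$. ∎

## 4. The global path

Choose $R$ and $L_1$ in Proposition 2 so that $F_\varepsilon$ is defined within distance $2$ of $\mathcal D\cup\{\mathsf b\}$. Restrict it to $\mathcal E$. The derivative $D_\zeta F_\varepsilon$ is the identity plus a compact operator plus a small operator. Hence, for finite $L$, $F_\varepsilon$ is an analytic Fredholm map of index one in $(L,\zeta)$.

### 4.1 The local branch

Near $\mathsf b$, let $\mathsf s(L,\zeta)$ be the coefficient in the $L^2$ projection of $\zeta$ onto $v_*(x)\cos(2\pi z/L)$. By Lemma 6 and the implicit function theorem, $F_\varepsilon$ has a $z$-independent zero $u_{*,\varepsilon}$, independent of $L$, which tends to $u_*$ as $\varepsilon\to0$.

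We follow the Crandall–Rabinowitz argument [CR]. At $\mathsf b$, the derivative $D_\zeta F_0$ is self-adjoint with kernel spanned by $v_*\cos\kappa_*z$. A Lyapunov–Schmidt reduction gives one scalar equation in $(\mathsf s,L)$, which holds identically at $\mathsf s=0$. It therefore has the form $\mathsf s\,b_\varepsilon(\mathsf s,L)=0$.

We have $b_0(0,L_*)=0$, and (13) gives $\partial_Lb_0(0,L_*)\ne0$. By Proposition 2(3), $b_\varepsilon\to b_0$ in $C^1$. So there is a neighbourhood $\mathcal V$ of $\mathsf b$, **independent of small $\varepsilon\ge0$**, in which the zeros of $F_\varepsilon$ consist of

* the line $(L,u_{*,\varepsilon})$, and
* an analytic curve $\Gamma_\varepsilon(s)$, parametrised by $\mathsf s=s$, with $\Gamma_\varepsilon\to\Gamma_0$ uniformly.

For $s\ne0$, the derivative at $\Gamma_\varepsilon(s)$ of $F_\varepsilon$ restricted to $\{\mathsf s=s\}$ is invertible, because $s\,\partial_Lb_\varepsilon\ne0$. A half-period translation sends $\Gamma_\varepsilon(s)$ to $\Gamma_\varepsilon(-s)$.

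Integration by parts in $z$ shows that $\mathsf s(L,u)>0$ when $0\ne-u_z\succeq_o0$. By Proposition 7(3), we may therefore shrink $\mathcal V$ so that $\mathcal D\cap\mathcal V$ is exactly the part of $\Gamma_0$ in $\mathcal V$ with $s>0$.

Fix $s_0>0$ with $\Gamma_0([0,s_0])\subset\mathcal V$, and put

$$\mathsf p=\Gamma_0(s_0),\qquad\mathcal K=\mathcal D\setminus\Gamma_0((0,s_0)).$$

The set $\mathcal K$ is compact.

### 4.2 Confinement of the perturbed solutions

**Lemma 8.** *There is $r_0>0$ with the following property. Suppose that $F_{\varepsilon_n}(L_n,\zeta_n)=0$, and that all $(L_n,\zeta_n)$ lie within distance $r_0$ of one point of $\mathcal K$. Assume either that $\varepsilon_n\to0$, or that $\varepsilon_n=\varepsilon$ is fixed and small and $L_n$ is bounded. Then a subsequence converges in $\mathcal E$ to a zero of $F_0$ or of $F_\varepsilon$, respectively.*

**Proof.** We may assume $L_n\to L$ and $\zeta_n\rightharpoonup\zeta$. Choose $\zeta_n'\to\zeta$ strongly on $\Omega_{L_n}$, and let $w_n=\zeta_n-\zeta_n'$. Then $w_n\rightharpoonup0$ and $\limsup\|w_n\|\le2r_0$. For small $r_0$, Lemma 3 and the Sobolev inequality give

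$$\langle F_0(L_n,\zeta_n),w_n\rangle=\|w_n\|^2-(P|w_n|^2,|w_n|^2)+o(1)\ge\tfrac12\|w_n\|^2+o(1).$$

In the first case, the left side tends to zero by Proposition 2(2). In the second case, $(F_\varepsilon-F_0)(L_n,\zeta_n')$ converges strongly. The Lipschitz bound in Proposition 2(2) then bounds the left side by $C\varepsilon^{1/4}\|w_n\|^2+o(1)$. In both cases $w_n\to0$, and the equation passes to the limit. ∎

Take an open ball $\mathcal B$ about $\mathsf p$, of radius at most $r_0$, whose closure lies in $\mathcal V\cap\{\mathsf s>0\}$. By Proposition 7(2), we can cover $\mathcal K\setminus\mathcal B$ by finitely many open balls centred on it, of radius at most $r_0$, whose closures contain neither $\mathsf p$ nor any zero of $F_0$ outside $\mathcal K$.

Let $\mathcal O$ be the union of these balls and $\mathcal B\cap\{\mathsf s>s_0\}$. Then:

* the zero set of $F_0$ in $\overline{\mathcal O}$ is $\mathcal K$;
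* $\mathcal K\cap\partial\mathcal O=\{\mathsf p\}$;
* near $\mathsf p$, the set $\mathcal O$ coincides with $\{\mathsf s>s_0\}$.

Let $Z_\varepsilon$ be the set of zeros of $F_\varepsilon$ in $\overline{\mathcal O}$ with $L<\infty$. Lemma 8 and §4.1 give the following facts, the last two for small $\varepsilon$.

**(Z1)** If $\varepsilon_n\to0$, any sequence of points of $Z_{\varepsilon_n}$ has a subsequence converging to a point of $\mathcal K$.

**(Z2)** $Z_\varepsilon\cap\partial\mathcal O=\{\Gamma_\varepsilon(s_0)\}$.

**(Z3)** $Z_\varepsilon\cap\{L\le j\}$ is compact for every finite $j$.

For (Z2), note that by (Z1) boundary zeros must approach $\mathsf p$, where §4.1 describes all zeros.

### 4.3 The period is unbounded

At a point of $\mathcal O$, a Lyapunov–Schmidt reduction identifies $Z_\varepsilon$ locally with a finite-dimensional real analytic set. Such sets are triangulable [Ł]. At $\Gamma_\varepsilon(s_0)$, the set $Z_\varepsilon$ is locally a half arc. Hence $Z_\varepsilon$ is locally path connected.

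Let $\mathcal C$ be the component of $Z_\varepsilon$ containing $\Gamma_\varepsilon(s_0)$. Suppose that $L$ is bounded on $\mathcal C$. Then $\mathcal C$ is compact by (Z3), and it is open in $Z_\varepsilon$.

Fredholm maps are locally proper. So $\mathcal C$ has a closed neighbourhood $\mathcal N$ in $\overline{\mathcal O}\cap\{L<\infty\}$ on which $F_\varepsilon$ is proper and has no other zeros. By (Z2), we may arrange that $\mathcal N$ meets $\partial\mathcal O$ only in a small piece of $\{\mathsf s=s_0\}$, on which $F_\varepsilon$ is a diffeomorphism onto a neighbourhood of zero.

By the Sard–Smale theorem [S], the smooth Fredholm map $F_\varepsilon$ has arbitrarily small regular values. By properness, the preimage in $\mathcal N$ of a sufficiently small one avoids the boundary of $\mathcal N$ relative to $\overline{\mathcal O}$. It is therefore a compact one-dimensional manifold with exactly one boundary point, the one on $\{\mathsf s=s_0\}$. This is impossible. Thus $L$ is unbounded on $\mathcal C$.

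For large $j$, the components of $\mathcal C\cap\{L>j\}$ are open and path connected. Any that extends beyond level $j+1$ meets the compact set $\mathcal C\cap\{L=j+1\}$, so there are finitely many of these. We can therefore choose nested components $U_j\supset U_{j+1}\supset\cdots$ on which $L$ is unbounded.

Pick a point in each $U_j$ and join it to the next point inside $U_j$. Precede these arcs by $\Gamma_\varepsilon([0,s_0])$ and a connecting arc in $\mathcal C$. We obtain a path of zeros $(L(s),\zeta(s))$, $s\ge0$, with $L(s)\to\infty$.

## 5. Proof of Theorem 1

Put $\ell(s)=\sqrt{a_2}L(s)/\varepsilon$ and $\eta(s)=S\zeta(s)+\Theta(S\zeta(s))$. By Proposition 2, this is a continuous path of even waves, and **(c)** holds.

This path corresponds to the sign $+$. For the sign $-$, apply Section 4 to $-F_\varepsilon(L,-\zeta)$, which has the same properties because $F_0$ is odd. We give the remaining arguments for $+$.

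**Proof of (e) and (a).** The bound on $|\eta|_2$ follows from (6) and (7). For $\zeta$ on the path, set

$$\zeta^\flat=(1-\Delta)^{-1}(\zeta P|\zeta|^2).$$

Then $\zeta^\flat$ is uniformly bounded in $H^{5/4}$, so $\|\langle K\rangle^{1/8}\widehat{\zeta^\flat}\|_1\le C$. Also $\|\zeta-\zeta^\flat\|\le C\varepsilon^{1/4}$. By (6) and (7),

$$|S\zeta^\flat|_1\le C\varepsilon,\qquad|\eta-S\zeta^\flat|_1\le C\varepsilon^{9/10+1/4}+C\varepsilon^{9/5}=o(\varepsilon).$$

Using (4), we obtain, uniformly in $s$, $x$ and $z$,

$$\eta=2\varepsilon c_0\operatorname{Re}\Big[\zeta^\flat\Big(\frac{\varepsilon x}{\sqrt{a_1}},\frac{\varepsilon z}{\sqrt{a_2}}\Big)e^{ix}\Big]+o(\varepsilon).\tag{14}$$

As $\varepsilon\to0$, any sequence of points on the paths has a subsequence converging to some $(L,u)\in\mathcal D\cup\{\mathsf b\}$. By the $H^{5/4}$ bound, $\zeta^\flat\to u$ locally uniformly. Since $u(0,0)\ge1$, formula (14) completes the proof of (e).

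At $s=0$, interpolation gives $\zeta^\flat\to u_*$ uniformly, and (14) is the expansion in (a). The other assertions in (a) follow from §4.1 and Proposition 2(1).

For finite $h$, the expansion in the appendix of [GSW1] shows that the Iooss–Kirchgässner wave of elevation satisfies $|\eta|_1=O(\varepsilon)$ and $E\eta\to u_*$ in $H^1$. By local uniqueness it is $\eta(0)$. The same applies to the wave of depression.

**Proof of (b).** The functions $\eta$ and $\zeta$ are invariant under the same translations in $z$, up to scaling. For $0<s\le s_0$, the first transverse Fourier mode of $\zeta$ is nonzero, which proves (b) there.

Suppose that (b) fails at points $(L_n,\zeta_n)\in Z_{\varepsilon_n}$ with $\varepsilon_n\to0$. Then $\zeta_n$ has a period $L_n/j_n$ with $j_n\ge2$, and hence a period $T_n\in[L_n/3,L_n/2]$. By (Z1), we may assume $(L_n,\zeta_n)\to(L,u)\in\mathcal K$.

If $L<\infty$, then $u(0,T)=u(0,0)$ for some $T\in[L/3,L/2]$. This contradicts Lemma 4(a). If $L=\infty$, the mass of $\zeta_n$ in a fixed ball equals its mass in the translate of that ball by $T_n$. The latter tends to zero by strong convergence. So $u=0$, again a contradiction.

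**Proof of (d).** By Proposition 2(2), there is $\delta>0$ such that, for small $\varepsilon$, the only zero of $F_\varepsilon(\infty,\cdot)$ in $H^1(\mathbb R^2;\mathbb C)$ with norm at most $\delta$ is $0$. By (Z1), we may assume that $Z_\varepsilon$ lies within $\delta/2$ of $\mathcal K$.

Fix such an $\varepsilon$. Let $s_n\to\infty$, and write $\eta_n=\eta(s_n)$ and $\zeta_n=\zeta(s_n)$. After passing to a subsequence, there is one point $(L',u)\in\mathcal K$ such that

$$\|\iota\zeta_n-\iota u\|_2\le\delta\quad\text{for all }n.\tag{15}$$

Let $X_n$ be any points in the strips $|z|\le\ell(s_n)/2$. By (e), a subsequence of $\eta_n(\cdot+X_n)$ converges in $C^3_{\rm loc}$ to some $\eta'\in H^4(\mathbb R^2)$. Lower semicontinuity of the total variation of the Fourier transforms gives $|\eta'|_1\le C\varepsilon$.

The kinetic energy per period is bounded. After additive constants are fixed, Schauder estimates for the Neumann problem give local $C^2$ convergence of the potentials up to the boundary, along a further subsequence. Thus $\eta'$ is a wave with $\ell=\infty$.

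For fixed $\varepsilon$, the map $E$ is a smooth Fourier multiplier with bounded derivatives, followed by multiplication by $e^{-ix}$ and a rescaling. It is therefore continuous on tempered distributions. Hence $E\eta'$ is a limit of translates of $\zeta_n$ multiplied by constants of modulus one. In particular $\|E\eta'\|<R$, and Proposition 2(1) gives $F_\varepsilon(\infty,E\eta')=0$.

Taking $X_n=0$ defines $\eta_\infty$. It is even in both variables and nonzero by (e), so it is a fully localised wave.

If instead $|X_n|\to\infty$, then (15) gives $\|E\eta'\|\le\delta$. Hence $E\eta'=0$ and $\eta'=0$. So $\eta_n$ and its derivatives up to order three tend to zero along every sequence escaping to infinity in the fundamental strips. The same is true of $\eta_\infty$, by the Riemann–Lebesgue lemma. The local $C^3$ convergence $\eta_n\to\eta_\infty$ is therefore uniform on the strips. This proves (d), and with it Theorem 1. ∎

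**Remark.** Section 4 also applies with $\varepsilon=0$, for any $\theta\in(0,1]$ and $\gamma>0$. Together with Proposition 7(1), it continues the local Davey–Stewartson branch of [GSW2] to infinite period and to fully localised solutions, whenever their coefficients $\gamma_1,\gamma_2,\gamma_3$ are positive.
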